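# A Robust Approximation Scheme for Fully Dynamic $k$-Median and $k$-Means with Optimal Recourse

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how much approximation quality is lost when a clustering may change only a few centers per insertion or deletion of a client. The number of changed centers is the recourse. We show that in every metric space a $(1+\epsilon)$-approximation with at most $k$ centers can be maintained deterministically, with amortized recourse $O(1/\epsilon^2)$ for $k$-median and $O(1/\epsilon^3)$ for $k$-means. Both bounds are optimal. For worst-case recourse, $k$-median has a sharp threshold: ratio $3/2+\epsilon$ is possible with recourse polynomial in $1/\epsilon$, while every ratio below $3/2$ requires recourse $\Omega(k)$. The algorithms are polynomial-time reductions to the static problem. One of their steps resembles an idea that Jansen and Klein developed for bin packing.

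## 1 Introduction

When the input of an optimization problem keeps changing, a solution should stay good without being rebuilt each time. Optimal solutions are badly suited for this, since one new element can alter them completely. Jansen and Klein [13] showed that approximate solutions of covering LPs behave much better. A short step along the segment towards an optimal solution changes little and saves a proportional amount. In their bin packing algorithm, the saved bins pay for the next arrival. This gives asymptotic ratio $1+\epsilon$ with migration polynomial in $1/\epsilon$.

We seek a similar guarantee for *consistent clustering*. Clients in a metric space are inserted and deleted, and we maintain at most $k$ centers. The $k$-median objective is the sum of the distances from the clients to their nearest centers. The $k$-means objective is the sum of the squared distances. The *recourse* of an update is the number of centers opened or closed.

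Lattanzi and Vassilvitskii [15] introduced the model for insertions only. Fichtenberger et al. [9] obtained a constant ratio with total recourse $k$ times a polylogarithmic factor. Still without deletions, Chan et al. [5] reached ratio $1+\epsilon$ with a similar recourse.

With deletions, Łącki et al. [14] and Forster and Skarlatos [10] gave constant-factor algorithms with constant worst-case recourse for $k$-center. For $k$-median, Bhattacharya et al. [3] achieved ratio $O(1/\epsilon)$ with amortized recourse $\tilde O(k^\epsilon)$. Bhattacharya, Costa and Farokhnejad [2] improved this to a large constant ratio with amortized recourse $O(\log^2\Delta)$, where $\Delta$ is the aspect ratio. Recently Fan [8] obtained worst-case bounds on both update time and recourse. Buchbinder et al. [4] compete with the best offline recourse, but open more than $k$ centers.

Łącki et al. [14] single out a basic question, which is repeated in [10]: what is the optimal recourse for a given approximation ratio? For fully dynamic $k$-median and $k$-means, we know of no earlier algorithm in the literature with recourse $o(k)$ and ratio close to $1$. Nor do we know of a lower bound that excludes any ratio. Tight thresholds of this kind are known for submodular maximization [7].

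### 1.1 Our Results

We treat $k$-median ($z=1$) and $k$-means ($z=2$) together. Given any static $\alpha$-approximation, we maintain

- an $(\alpha+\epsilon)$-approximation with amortized recourse $O(\epsilon^{-(z+1)})$ (Theorem 8), and
- a $(\frac{3+3^z}{4}\alpha+\epsilon)$-approximation with worst-case recourse $O(\epsilon^{-4(z+1)})$ (Theorem 9).

These bounds do not depend on $k$, the number of clients, their weights or the aspect ratio. Theorem 11 shows that recourse $\Theta(\epsilon^{-(z+1)})$ is optimal for ratio $1+\epsilon$.

The table gives the infimum of the ratios attainable with recourse independent of $k$, when running time is unrestricted. Below the stated values, recourse $\Omega(k)$ is necessary (Theorems 12 and 13).

| Centers | Recourse | $k$-median | $k$-means |
|---|---|---|---|
| anywhere in the space | amortized | $1$ | $1$ |
| anywhere in the space | worst case | $3/2$ | between $23/8$ and $3$ |
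| only at current clients | amortized | $2$ | $4$ |

In Section 2 we develop the analogue of the step of Jansen and Klein. We move a small fraction of the way towards a solution that has fewer centers but may be far more expensive. The freed centers absorb the next updates. In Section 3 we prove a sensitivity theorem, which says that many centers have to change only if such a smaller solution exists. We also show how to follow the whole segment between two solutions. Section 4 contains the dynamic algorithms and the lower bounds.

Several ingredients have predecessors. Phases with spare centers, robust centers and the pairing of well-separated centers come from [9], and were refined to accuracy $1+\epsilon$ for insertions in [5]. A constant-factor form of Corollary 2(b) appears in [2]. Our main technical addition is a notion of robustness that passes from one solution to the next without accumulating error. It lets us bound the changes in each single phase, with no logarithmic factor.

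## 2 Robustness of approximate clusterings

Let $(V,d)$ be a given finite metric space, let $2\le k\le|V|$, and fix $z\ge1$. We need finiteness only for the existence of optimal solutions and for running times, so the ratio and recourse bounds also hold in Euclidean space.

A *client* $p$ has a location in $V$ and a weight $w_p>0$. For a finite client set $P$ and a nonempty set $U\subseteq V$ of centers, let
$$\mathrm{cost}(P,U)=\sum_{p\in P}w_p\,d(p,U)^z .$$
The minimum over all sets of at most $j$ centers is $\mathit{OPT}_j(P)$. The *cluster* of a center consists of the clients nearest to it, with ties broken by a fixed order on $V$. We write $w(Q)$ for the total weight of a client set $Q$. Throughout, $\epsilon\in(0,1]$.

If $U$ and $D$ both cost at most $Z$ and $\lambda,\lambda'\ge0$, then Minkowski's inequality gives
$$\sum_{p\in P}w_p\big(\lambda\,d(p,U)+\lambda'\,d(p,D)\big)^z\le(\lambda+\lambda')^zZ. \tag{1}$$

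The following theorem plays the role of Theorem 1 in [13], with centers in place of bins. Its proof is the standard projection argument (see [6]).

**Theorem 1.** *Let $U$ and $D$ both have cost at most $Z$, and let $|U|>|D|$. For every integer $0\le t\le|U|-|D|$ we can compute $U'\subseteq U$ with $|U'|=|U|-t$ and*
$$\mathrm{cost}(P,U')\le\mathrm{cost}(P,U)+\frac{t}{|U|-|D|}\,3^zZ .$$

*Proof.* For each center of $D$, mark a nearest center of $U$. Every client $p$ then has a marked center within distance $2d(p,D)+d(p,U)$. Let the price of $u\in U$ be the sum of $w_p(2d(p,D)+d(p,U))^z$ over its cluster. By (1), the prices sum to at most $3^zZ$.

At least $|U|-|D|$ centers are unmarked. We remove the $t$ cheapest of them. The cost grows by at most their total price. ∎

**Remark 1.** Let $I$ be the set of locations of $P'\setminus P$. Then $\mathrm{cost}(P',U\cup I)\le\mathrm{cost}(P,U)$ for every $U$. If $|P\triangle P'|\le\tau<k$, applying this in both directions gives
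$$\mathit{OPT}_{k+\tau}(P)\le \mathit{OPT}_k(P')\le \mathit{OPT}_{k-\tau}(P).$$

**Corollary 2.** *Let $D$ have $k-N$ centers and cost at most $K\cdot \mathit{OPT}_k(P)$, where $K\ge1$ and $0\le N<k$. Put $\theta=\epsilon/(4\cdot3^zK)$ and $\ell=\lfloor\theta N\rfloor$.*

*(a) Given $U$ with $|U|\le k+\ell$ and cost at most $K\cdot \mathit{OPT}_k(P)$, we can compute $U^-\subseteq U$ with $|U^-|=\min\{|U|,k-\ell\}$ and*
$$\mathrm{cost}(P,U^-)\le\mathrm{cost}(P,U)+\tfrac\epsilon2\mathit{OPT}_k(P).$$

*(b) If $|P\triangle P'|\le\ell$, then $|\mathit{OPT}_k(P')-\mathit{OPT}_k(P)|\le\frac\epsilon2\mathit{OPT}_k(P)$.*

*Proof.* For (a) we may assume that $t=|U|-k+\ell$ is positive. Since $t\le2\ell$,
$$\frac{t}{|U|-|D|}=\frac{t}{t+N-\ell}\le\frac{2\ell}{N+\ell}\le2\theta ,$$
and Theorem 1 gives the claim.

For (b), apply (a) to an optimal solution with at most $k+\ell$ centers. This shows $\mathit{OPT}_{k-\ell}(P)-\mathit{OPT}_{k+\ell}(P)\le\frac\epsilon2\mathit{OPT}_k(P)$. By Remark 1, both $\mathit{OPT}_k(P)$ and $\mathit{OPT}_k(P')$ lie between $\mathit{OPT}_{k+\ell}(P)$ and $\mathit{OPT}_{k-\ell}(P)$. ∎

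## 3 Algorithmic Use

Corollary 2 buys time when many centers can be spared. When few can be spared, we show that most old centers can be kept. For this, each center has to be chosen well within its own cluster.

### 3.1 Robust Centers

For a nonempty client set $Q$ and $x\in V$, let $\sigma(x,Q)=(\mathrm{cost}(Q,\{x\})/w(Q))^{1/z}$. By Minkowski's inequality,
$$|\sigma(x,Q)-\sigma(y,Q)|\le d(x,y)\le\sigma(x,Q)+\sigma(y,Q). \tag{2}$$
Let $P(x,s)=\{p\in P: d(p,x)\le s\}$. Discarding the farthest clients does not increase a mean. Hence, for $P(x,s)\subseteq Q\subseteq P$,
$$\sigma(x,Q)\le s\quad\Longrightarrow\quad P(x,s)\ne\emptyset\ \text{ and }\ \sigma(x,P(x,s))\le\sigma(x,Q). \tag{3}$$

We call $c$ an *$\epsilon$-center* of $Q$ if $\sigma(c,Q)\le(1+\epsilon)\sigma(o,Q)$ for all $o\in V$. Adding distant clients preserves this property with the same $\epsilon$.

**Lemma 3.** *Let $c$ be an $\epsilon$-center of $Q$ and let $Q\subseteq Q'$. Suppose all clients of $Q'\setminus Q$ have distance at least $r$ from $c$.*

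*(a) If $d(c,o)\le\epsilon r/2$, then $\sigma(c,Q')\le(1+\epsilon)\sigma(o,Q')$.*

*(b) If $\sigma(c,Q')\le\epsilon r/4$, then $c$ is an $\epsilon$-center of $Q'$.*

*Proof.* (a) Every $p\in Q'\setminus Q$ satisfies $d(p,o)\ge(1-\epsilon/2)d(p,c)\ge d(p,c)/(1+\epsilon)$. So $c$ costs at most $(1+\epsilon)^z$ times as much as $o$, both on $Q$ and on $Q'\setminus Q$.

(b) We only need to consider points $o$ with $\sigma(o,Q')<\sigma(c,Q')$. By (2) they satisfy $d(c,o)\le\epsilon r/2$, so (a) applies. ∎

Put $\eta=\epsilon/250$. A radius $s>0$ is *tight at $x$* if $P(x,s)\neq\emptyset$ and $\sigma(x,P(x,s))\le\eta s$. The point $x$ is *$R$-robust* if the following holds for every $s\in(0,R]$: if all radii in $[s,R]$ are tight at $x$, then $x$ is an $\epsilon$-center of $P(x,s)$.

Let $A$ be a set of $k$ centers. For $a\in A$, let $C_a$ be its cluster and let $\rho_A(a)=d(a,A\setminus\{a\})$. The open ball of radius $\rho_A(a)/2$ around $a$ is its *private ball*. Private balls are pairwise disjoint, and every client in the private ball of $a$ belongs to $C_a$.

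A point $c$ *represents* $a$ if

- **(R1)** $\mathrm{cost}(C_a,\{c\})\le(1+\epsilon)^z\,\mathrm{cost}(C_a,\{a\})$, and
- **(R2)** $c$ is $\rho_A(a)/10$-robust.

A *representation* of $(P,A)$ is a set $S$ consisting of one representative for each $a\in A$. It satisfies $|S|\le k$ and $\mathrm{cost}(P,S)\le(1+\epsilon)^z\mathrm{cost}(P,A)$.

**Algorithm 1.** The input is $P$, $A$ and a center $a\in A$.

1. Put $R=\rho_A(a)/10$ and $s_i=R/2^i$ for $i\ge0$. Start with $c_0=a$ and $i=0$.
2. If $s_i$ is not tight at $c_i$, or if $\sigma(c_i,P(c_i,s_i))=0$, return $c_i$.
3. Let $c_{i+1}$ be an $\epsilon$-center of $Q_{i+1}=P(c_i,s_i/4)$. Increase $i$ and go to step 2.

**Theorem 4.** *Algorithm 1 terminates and returns a representative of $a$.*

*Proof.* **Termination:** In step 3, (3) shows that $Q_{i+1}\ne\emptyset$ and $\sigma(c_i,Q_{i+1})\le\eta s_i$. Once $s_i$ is below every positive distance between clients, $Q_{i+1}$ lies at a single location. Then $c_{i+1}$ is this location, and the algorithm stops.

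Let $c=c_j$ be the output. By the stopping rule, either $s_j$ is not tight at $c$, or all clients of $P(c,s_j)$ lie at $c$. In both cases the condition for $R$-robustness holds for every $s\le s_j$. If $j=0$ we are done, so let $j\ge1$.

**Distances:** By (2) we have $d(c_i,c_{i+1})\le3\eta s_i$, and so $d(c_i,c)\le6\eta s_i$.

Let $1\le i\le j$ and $s\in[s_{i+1},s_i]$. Then $P(c,s)\subseteq P(c_{i-1},s_{i-1})$. Tightness of $s_{i-1}$ at $c_{i-1}$ and (2) give $\sigma(c,P(c_{i-1},s_{i-1}))\le7\eta s_{i-1}=28\eta s_{i+1}$. By (3),
$$\sigma(c,P(c,s))\le\epsilon s_{i+1}/8. \tag{4}$$
For $i=0$, inequality (4) holds for every $s\in[s_1,s_0]$ that is tight at $c$.

**Property (R2):** We have $Q_j=P(c_{j-1},s_j/2)$ and $d(c_{j-1},c)\le s_j/4$. So $Q_j\subseteq P(c,s_j)$, and all clients outside $Q_j$ have distance at least $s_j/4$ from $c$. By (4) and Lemma 3(b), $c$ is an $\epsilon$-center of $P(c,s_j)$.

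Now apply (4) and Lemma 3(b) for $i=j-1,\dots,0$, with $Q=P(c,s_{i+1})$ and $r=s_{i+1}$. This shows that $c$ is an $\epsilon$-center of $P(c,s)$ for all $s\in[s_j,s_1]$ and for all tight $s\in[s_1,R]$.

**Property (R1):** We have $d(a,c)\le12\eta s_1\le\epsilon s_1/2$, and hence $P(c,s_1)\subseteq C_a$. Apply Lemma 3(a) with $Q=P(c,s_1)$, $Q'=C_a$, $r=s_1$ and $o=a$. ∎

### 3.2 Changing the Instance

Let $S$ be a representation of $(P,A)$. We are given another client set $P'$ and an arbitrary set $B$ of $k$ centers. We look for a representation of $(P',B)$ that is close to $S$. Put $\kappa=\eta/60$ and $\Gamma=(3/\kappa)^z$.

**Algorithm 2.**

1. Call $a\in A$ *touched* if it is the nearest center in $A$ of some client of $P\triangle P'$. Call an untouched $a$ *loose* if
$$\sum_{p\in C_a}w_p\big(d(p,A)+d(p,B)\big)^z\ \ge\ w(C_a)\,(\kappa\rho_A(a))^z.$$
Let $G$ be the set of centers that are neither touched nor loose.
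2. For $a\in G$, let $b(a)$ be a nearest center in $B$. If $\rho_A(a)/3\le\rho_B(b(a))\le3\rho_A(a)$, then $b(a)$ *inherits* the representative of $a$.
3. Run Algorithm 1 on $(P',B)$ for all other centers of $B$. Return the resulting set $S'$.

**Theorem 5.** *The set $S'$ is a representation of $(P',B)$. Moreover, there is an integer $0\le n<k$ with*
$$|S\triangle S'|\le6\,|P\triangle P'|+12n\qquad\text{and}\qquad \mathit{OPT}_{k-n}(P)\le\Gamma Z,$$
*where $Z=\max\{\mathrm{cost}(P,A),\mathrm{cost}(P',B)\}$.*

*Proof.* Let $a\in G$. Its cluster is nonempty, and $d(a,B)\le d(p,A)+d(p,B)$ for all $p\in C_a$. Since $a$ is not loose,
$$d(a,b(a))\le\kappa\rho_A(a)\qquad\text{and}\qquad\sigma(a,C_a)\le\kappa\rho_A(a). \tag{5}$$
So $b(a)$ lies in the private ball of $a$, and the map $a\mapsto b(a)$ is injective.

**Inherited representatives:** Suppose $b=b(a)$ inherits $c$. Write $\rho=\rho_A(a)$, $R=\rho/10$ and $R'=\rho_B(b)/10$. Both $R$ and $R'$ lie in the interval $J=[\rho/30,\,3\rho/10]$. From (R1), (5) and (2) we get
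$$\sigma(c,C_a)\le2\kappa\rho,\qquad d(a,c)\le3\kappa\rho,\qquad d(b,c)\le4\kappa\rho.$$

The ball of radius $3\rho/10$ around $c$ lies in the private ball of the untouched center $a$. Hence $P'(c,s)=P(c,s)\subseteq C_a$ for all $s\le3\rho/10$. For $s\in J$, (3) gives $\sigma(c,P(c,s))\le2\kappa\rho\le\eta s$. Thus all radii in $J$ are tight at $c$.

To check (R2), let all radii in $[s,R']$ be tight at $c$.

- If $s\le R$, then all radii in $[s,R]$ are tight. Since $c$ is $R$-robust for $P$, it is an $\epsilon$-center of $P(c,s)$.
- If $s>R$, we use that $c$ is an $\epsilon$-center of $P(c,R)$, because $R$ is tight. Since $\sigma(c,P(c,s))\le2\kappa\rho\le\epsilon R/4$, Lemma 3(b) shows that $c$ is an $\epsilon$-center of $P(c,s)$.

In particular, $c$ is an $\epsilon$-center of $P'(c,R')$. As $d(b,c)\le\epsilon R'/2$, this set lies in the cluster of $b$, and Lemma 3(a) gives (R1).

**Number of changes:** Let $u=k-|G|=|B\setminus b(G)|$. For distinct $a,a'\in G$, (5) gives
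$$|d(b(a),b(a'))-d(a,a')|\le2\kappa\,d(a,a'). \tag{6}$$

Suppose $a\in G$ and $\rho_B(b(a))<\rho_A(a)/3$. By (6), a nearest neighbor of $b(a)$ in $B$ is not in $b(G)$. It is within distance $(\frac13+\kappa)\rho_A(a)$ of $a$, so it lies in the private ball of $a$. Private balls are disjoint, so there are at most $u$ such centers $a$.

Suppose $a\in G$ and $\rho_B(b(a))>3\rho_A(a)$. By (6), a nearest neighbor of $a$ in $A$ is not in $G$. It is within distance $(1+\kappa)\rho_A(a)$ of $b(a)$, so it lies in the private ball of $b(a)$ with respect to $B$. Again there are at most $u$ such centers $a$.

Thus at least $k-3u$ centers of $B$ inherit, and $|S\triangle S'|\le6u$.

**A smaller solution:** Take a minimum spanning tree on $A$ and color it properly with two colors. Every center is adjacent in the tree to one of its nearest neighbors, and this neighbor has the other color.

Choose a color that contains at least half of the loose centers. Let $Y$ be the set of loose centers of this color, and let $n=|Y|<k$. Then $u\le|P\triangle P'|+2n$, which proves the first bound.

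For $a\in Y$ and $p\in C_a$ we have $d(p,A\setminus Y)\le d(p,A)+\rho_A(a)$. These clusters lie in $P\cap P'$. So looseness and (1) give $\sum_{a\in Y}w(C_a)\rho_A(a)^z\le(2/\kappa)^zZ$. By Minkowski's inequality, $\mathrm{cost}(P,A\setminus Y)\le(1+2/\kappa)^zZ\le\Gamma Z$. ∎

### 3.3 Gradual Transitions

For worst-case bounds we must pass from a solution $U$ to a solution $W$ one center at a time. We round the points of the segment between them simultaneously, using the stars known from bi-point rounding [12, 16].

Let $|U|,|W|\le k'$ and $M=|U\triangle W|$, and let $Z$ be the larger of the two costs on $P$. Let $q$ be a power of two, and put $\beta=(3+3^z)/4$.

**Algorithm 3.**

1. Map each $u\in U\setminus W$ to a nearest center $\pi(u)\in W$. Call $v\in W\setminus U$ *popular* if it has at least $q$ preimages. Each other $v\in W\setminus U$ forms a *group* together with its preimages. All remaining centers of $U\cup W$ form singleton groups.
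2. For a client $p$, let $u_p\in U$ and $v_p\in W$ be its nearest centers, and let $y_p=w_p(2d(p,U)+d(p,W))^z$. The *load* of a group is the sum of $y_p$ over all clients with $u_p$ or $v_p$ in the group. A group is *heavy* if its load exceeds $Z/(8\cdot3^zq^2)$. Let $H$ consist of the popular centers and the members of heavy groups.
3. Give the groups uniform, 4-wise independent times in $\{1,\dots,q\}$, and let $T(v)$ be the time of the group of $v$. For $0\le j\le q$ put
$$X_j=H\cup\{u\in U:T(u)>j\}\cup\{v\in W:T(v)\le j\}.$$
4. Search the sample space for an outcome in which all sets $X_j$ and $X_{j-1}\cup X_j$ satisfy the bounds of Theorem 6.
5. Pass through $U,\ X_0,\ X_0\cup X_1,\ X_1,\ X_1\cup X_2,\ \dots,\ X_q,\ W$, changing one center at a time.

**Theorem 6.** *Algorithm 3 transforms $U$ into $W$ by $M$ single changes. Every intermediate set has at most $k'+3M/q+17\cdot9^zq^3$ centers and cost at most $(\beta+q^{-1/2})Z$.*

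*Proof.* Each center of $U\triangle W$ changes once, and no other center changes. Every intermediate set is contained in some $X_{j-1}\cup X_j$, and it contains $U$, $W$ or some $X_j$ with $j\ge1$. Fix $1\le j\le q$. By the union bound, it suffices to show that the size bound for $X_{j-1}\cup X_j$ and the cost bound for $X_j$ each fail with probability at most $1/(4q)$.

**Number of centers:** By (1), the loads sum to at most $2\cdot3^zZ$. So there are at most $16\cdot9^zq^2$ heavy groups. Groups have at most $q$ members, and at most $M/q$ centers are popular. Hence $|H|\le M/q+16\cdot9^zq^3$.

The size of $\{u\in U:T(u)\ge j\}\cup\{v\in W:T(v)\le j\}$ has mean at most $k'+M/q$. Its variance is at most the sum of the squared sizes of the groups in $U\triangle W$, and this sum is at most $qM$. Note that $M/q+q^3\ge2q\sqrt M$. By Chebyshev's inequality, the size exceeds its mean by more than $M/q+q^3$ with probability at most $1/(4q)$.

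**Approximation:** For a client $p$ write $a=d(p,U)$ and $b=d(p,W)$. If $u_p\notin X_j$, then $\pi(u_p)\in X_j$, and this center is within distance $2a+b$ of $p$.

Let $F_p$ be the smallest of the following values: $y_p$; $w_pa^z$ if $u_p\in X_j$; and $w_pb^z$ if $v_p\in X_j$. Then $\mathrm{cost}(P,X_j)\le F:=\sum_pF_p$.

Put $x=j/q$. The events $T(u_p)>j$ and $T(v_p)\le j$ are either independent or complementary. In both cases,
$$\mathbb E F_p\le w_p\big((1-x)a^z+x^2b^z+x(1-x)(2a+b)^z\big).$$
Summing and using (1) gives $\mathbb EF\le\big(1+x(1-x)(3^z-1)\big)Z\le\beta Z$.

The variable $F_p\in[0,y_p]$ depends only on the times of the non-heavy groups that contain $u_p$ or $v_p$. So $F_p$ and $F_{p'}$ are independent unless they share such a group, and in that case their covariance is at most $y_py_{p'}$. Therefore $\mathrm{Var}\,F$ is at most the sum of the squared loads of the non-heavy groups, which is at most $Z^2/(4q^2)$. By Chebyshev's inequality, $F>(\beta+q^{-1/2})Z$ has probability at most $1/(4q)$. ∎

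## 4 Approximation scheme for dynamic clustering

The client set is initially empty, and each update inserts or deletes one client. The algorithm starts with $k$ arbitrary centers and outputs at most $k$ centers after every update. The recourse of an update is the size of the symmetric difference of consecutive outputs.

We assume a subroutine $\mathrm{Static}(P,j)$ that returns $j\le k$ centers of cost at most $\alpha\,\mathit{OPT}_j(P)$. Exhaustive search gives $\alpha=1$. Constants hidden in the asymptotic notation depend only on $z$ and $\alpha$.

### 4.1 Phases

Define
$$\Lambda=2\alpha^2\Gamma,\qquad\theta=\frac{\epsilon}{4\cdot3^z\alpha\Lambda},\qquad\gamma=8\cdot3^z\alpha^2,\qquad\mu=\frac{(1+\epsilon)^z\alpha+\epsilon/2}{1-\epsilon/2}.$$
Then $\theta=\Theta(\epsilon^{z+1})$, $\theta\le\epsilon^2/6$, $\mu=\alpha+O(\epsilon)$ and $\mu\le\alpha\Lambda$.

A phase starts with a client set $P$, the solution $A=\mathrm{Static}(P,k)$ and a representation $S$ of $(P,A)$. In the first phase, $P=\emptyset$ and $S=A$ is the initial center set.

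Let $N\in\{0,\dots,k-1\}$ be maximal such that $D=\mathrm{Static}(P,k-N)$ costs at most $\Lambda\,\mathrm{cost}(P,A)$. The value $0$ always qualifies. The *slack* of the phase is $\ell=\lfloor\theta N\rfloor$. Corollary 2 applies with $K=\alpha\Lambda$.

At the end of the phase the client set is $P'$. We compute $B=\mathrm{Static}(P',k)$ and obtain $S'$ by Algorithm 2. The next phase starts with $P'$, $B$ and $S'$, and has parameters $N'$ and $\ell'$.

**Lemma 7.** *Suppose the phase has at most $\max\{1,\ell\}$ updates.*

*(a) $|S\triangle S'|\le13(\ell+1)/\theta$.*

*(b) If $\ell\ge1$, then $\ell\le\gamma(\ell'+2)$.*

*Proof.* (a) Take $n$ and $Z$ from Theorem 5. It suffices to show $n\le(\ell+1)/\theta$.

**Case 1:** $\mathit{OPT}_k(P')\le2\,\mathrm{cost}(P,A)$. Then $Z\le2\alpha\,\mathrm{cost}(P,A)$. So $\mathrm{Static}(P,k-n)$ costs at most $\alpha\Gamma Z\le\Lambda\,\mathrm{cost}(P,A)$. Hence $n\le N<(\ell+1)/\theta$.

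**Case 2:** $\mathit{OPT}_k(P')>2\,\mathrm{cost}(P,A)$. Corollary 2(b) forces $\ell=0$, so the phase has one update. Also $Z\le\alpha\,\mathit{OPT}_k(P')$. If $n\ge1$, apply Theorem 1 with $t=1$ to $A$ and an optimal solution with at most $k-n$ centers. Together with Remark 1 this gives
$$\mathit{OPT}_k(P')\le \mathit{OPT}_{k-1}(P)\le\Big(\frac12+\frac{3^z\alpha\Gamma}{n}\Big)\mathit{OPT}_k(P').$$
Since $\mathit{OPT}_k(P')>0$, we get $n\le2\cdot3^z\alpha\Gamma\le1/\theta$.

(b) Add the locations of $P'\setminus P$ to $D$. The result has at most $k-N+\ell\le k-N/2$ centers. By Remark 1 and Corollary 2(b), its cost on $P'$ is at most $2\alpha\Lambda\,\mathrm{cost}(P',B)$. Theorem 1, applied to $B$ with $t=\lfloor N/\gamma\rfloor$, gives
$$\mathit{OPT}_{k-t}(P')\le\Big(1+\frac{\Lambda}{2\alpha}\Big)\mathrm{cost}(P',B)\le\frac\Lambda\alpha\,\mathrm{cost}(P',B).$$
Thus $N'\ge t$, and $\ell\le\theta N\le\theta\gamma(N'+1)\le\gamma(\ell'+2)$. ∎

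### 4.2 Amortized Recourse

**Algorithm 4.** Each phase starts with output $S$ and lasts $\max\{1,\ell\}$ updates.

1. Compute $S^-$ by Corollary 2(a).
2. Handle all updates except the last as follows. On a deletion, do nothing. On an insertion, drop one remaining center of $S\setminus S^-$ if there is one, and add the location of the new client. Added locations stay open.
3. After the last update, output $S'$.

**Theorem 8.** *Algorithm 4 maintains an $(\alpha+O(\epsilon))$-approximation with at most $k$ centers. For every $t$, the first $t$ updates have total recourse $O(t/\epsilon^{z+1})$.*

*Proof.* **Feasibility:** In step 2 the output has at most $\max\{|S|,|S^-|+\ell\}\le k$ centers. Also $|S'|\le k$.

**Approximation:** In step 2 the output contains $S^-$ and all inserted locations. By Remark 1 and Corollary 2(a), it costs at most $((1+\epsilon)^z\alpha+\epsilon/2)\,\mathit{OPT}_k(P)$. By Corollary 2(b), its ratio is at most $\mu$. The set $S'$ has ratio at most $(1+\epsilon)^z\alpha$.

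**Recourse:** Each update in step 2 has recourse at most $2$. By Lemma 7(a), the last update has recourse at most $2\ell+13(\ell+1)/\theta$. We charge this to the $\max\{1,\ell\}$ updates of the phase just completed, at $O(1/\theta)$ each. ∎

Taking $\alpha=1$ and rescaling $\epsilon$ by a constant gives the approximation scheme.

### 4.3 Worst-Case Recourse

We now spread the switch to $S'$ over the following phase. Lemma 7(b) ensures that this phase is long enough. Let $q$ be the smallest power of two with $q\ge360\gamma/\theta$, and let $L=68\cdot9^zq^3$.

**Algorithm 5.** Let $U$ be the output at the start of the phase.

1. If $\ell<L$, the phase has one update, after which we output $S'$. Otherwise it has $\tau=\lfloor\ell/2\rfloor$ updates, and we continue with step 2.
2. Compute $U^-$ and $S^-$ by Corollary 2(a), and put $M=|U^-\triangle S^-|$. Form a list of single changes. It first closes $U\setminus U^-$ and then follows Algorithm 3 from $U^-$ to $S^-$, with respect to $P$.
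3. Start with $X=U$. At each update, apply the next $\lceil(\ell+M)/\tau\rceil$ changes of the list to $X$, as long as any remain. Output $X\cup I$, where $I$ is the set of locations inserted in this phase.

**Theorem 9.** *Algorithm 5 maintains a $(\beta\alpha+O(\epsilon))$-approximation with at most $k$ centers, where $\beta=(3+3^z)/4$. Every update has recourse $O(\epsilon^{-4(z+1)})$.*

*Proof.* We show by induction that at the start of each phase
$$|U|\le k,\qquad\mathrm{cost}(P,U)\le\mu\,\mathit{OPT}_k(P),\qquad|U\triangle S|\le28\gamma(\ell+2)/\theta. \tag{7}$$
This holds whenever $U=S$. So it holds initially and after every phase with $\ell<L$. By (7) and Lemma 7(a), such a phase has recourse $O(L/\theta)=O(\theta^{-4})$. From now on let $\ell\ge L$.

**Recourse:** We have $M\le|U\triangle S|+2\ell\le30\gamma\ell/\theta$. So each update has recourse $O(1/\theta)$.

**Feasibility:** While $U\setminus U^-$ is being closed, each update removes a center from $X$ and adds at most one to $I$. Afterwards, Theorem 6 with $k'=k-\ell$ gives $|X|\le k-\ell+\ell/4+\ell/4$. Since $|I|\le\ell/2$, the output has at most $k$ centers.

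**Approximation:** Both $U^-$ and $S^-$ cost at most $(\mu+\epsilon/2)\mathit{OPT}_k(P)$, and $q^{-1/2}\le\epsilon$. By Theorem 6, Remark 1 and Corollary 2(b), the ratio is at most
$$\frac{(\beta+\epsilon)(\mu+\epsilon/2)}{1-\epsilon/2}=\beta\alpha+O(\epsilon).$$

**Invariant:** The list has at most $\ell+M$ entries, so the phase ends with output $U'=S^-\cup I$. As in Theorem 8, its ratio is at most $\mu$. By Lemma 7,
$$|U'\triangle S'|\le2\ell+13(\ell+1)/\theta\le28\ell/\theta\le28\gamma(\ell'+2)/\theta.$$
So (7) holds for the next phase. ∎

### 4.4 Centers at Clients

Some formulations allow centers only at locations of current clients. The following conversion is due to [3]. We include a short proof that applies to each single update.

**Lemma 10.** *Every dynamic algorithm can be converted into one that opens centers only at current clients. The cost grows by a factor of at most $2^z$, and an update with recourse $r$ now has recourse at most $2r+2$.*

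*Proof.* Order the pairs of a center and a client by distance, breaking ties by a fixed rule. Compute the greedy matching between the open centers and the current clients. Output the locations of the matched clients.

For each center $c$, the client in its first pair is nearest to $c$, and this client is matched to some center. So every client $p$ has an output location within distance $2d(p,c)$.

Now add or delete one center or client, and consider the symmetric difference of the two matchings. The first edge of a component cannot exist in both graphs: the run that rejected it would have chosen an earlier adjacent edge, which lies in the same component. So every component contains the changed vertex, and the symmetric difference is empty or a single path. Hence at most two clients change their status. ∎

With Theorem 8 this gives ratio $2^z+\epsilon$ and amortized recourse $O(\epsilon^{-(z+1)})$ in this model.

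### 4.5 Lower Bounds

The following bounds hold for every algorithm that meets the stated ratio after each update, regardless of running time. They hold even if the updates are known in advance.

**Theorem 11.** *For $\epsilon\le1/630$ and all sufficiently large $k$, ratio $1+\epsilon$ requires amortized recourse $\Omega(\epsilon^{-(z+1)})$.*

*Proof.* Put $g=30\epsilon$. Define $\delta$ and $\lambda$ by $(1+\delta)^z=1+g$ and $\lambda^z=1-g$. Let $\omega=\delta^{-z}$ and $n=\lfloor\omega/g\rfloor$. Since $\delta\le g\le1/21$, we have $\omega\ge21$, $20\le ng\le\omega$ and $n=\Omega(\epsilon^{-(z+1)})$. We take $k=n+1$. Larger $k$ is handled by adding remote clients that each need a center of their own.

**Instance:** The metric is a tree with a hub $h$ and $n$ legs. Leg $i$ consists of points $x_i,y_i,y_i'$, and the path $h,x_i,y_i,y_i'$ has edge lengths $\lambda,1,\delta$. The set $P$ has clients of weights $1$, $\omega$ and $\omega(1+g/2)$ at $x_i$, $y_i$ and $y'_i$. One more client $f$ is so remote that it needs its own center. We alternate between $P$ and $P\cup\{f\}$.

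Call a leg *simple* if it contains exactly one center and this center is $y_i$ or $y_i'$. Since $2\lambda\ge1+\delta$, centers on other legs do not help a simple leg. Its cost is as follows.

| | center $y_i$ | center $y_i'$ |
|---|---|---|
| hub closed | $2+g/2$ | $2+g$ |
| hub open | $2-g/2$ | $2-g$ |

So $\mathit{OPT}_k(P)\le n(2-g)$ and $\mathit{OPT}_k(P\cup\{f\})\le n(2+g/2)$. A $(1+\epsilon)$-approximation exceeds the respective bound by at most $3\epsilon n=ng/10$.

**Every leg contains $y_i$ or $y'_i$ as a center:** Suppose $j\ge1$ legs contain neither. Each of them costs at least $2\omega$, and at most $j+1$ other legs are not simple. The total cost is at least
$$2\omega j+(n-2j-1)(2-g)\ge2n+\omega-6>2n+0.6\,ng,$$
which is too large for both instances.

**Recourse:** For $P\cup\{f\}$, it follows that all legs are simple and the hub is closed. So at most $n/5$ legs use $y_i'$.

For $P$, at most one leg is not simple. If $m$ simple legs use $y_i$, the cost is at least $n(2-g)-2+mg/2$. Hence $m\le n/5+4/g\le2n/5$, and at least $3n/5-1$ legs use $y_i'$.

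Every insertion or deletion of $f$ therefore has recourse at least $2n/5-1$. ∎

Let $a=2^z-1$, $b=3^z-2^z$ and $\beta'=1+ab/(a+b)$. For $k$-median we have $\beta'=\beta=3/2$. For $k$-means we have $\beta'=23/8$.

**Theorem 12.** *For $\delta>0$ and $k\ge2^{z+1}/\delta$, ratio $\beta'-\delta$ requires worst-case recourse $\Omega(\sqrt\delta\,k)$, even with unit weights.*

*Proof.* **Instance:** We use the shortest-path metric of a bipartite graph. One side consists of $u_1,\dots,u_k$ and $v_1,\dots,v_k$. The other side has three locations for each cell $(i,j)$ of a $k\times k$ grid. The first is adjacent only to $u_i$, the second to $u_i$ and $v_j$, and the third only to $v_j$.

Each cell has one client, initially at its first location. We move the clients one by one to their second locations, and then one by one to their third locations. A move takes two updates. We consider the solutions before the first move and after each move. At these times the optimum is at most $k^2$, by opening all $u_i$ or all $v_j$.

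**Balanced solutions are expensive:** Suppose a solution opens $xk$ of the $u_i$ and $yk$ of the $v_j$. It opens at most $(1-x-y)k$ cell locations. So in at least $yk$ rows neither $u_i$ nor any cell location is open. Call these rows *bare*. In the same way, at least $xk$ columns are bare.

A client that is not at a center has distance at least $1$ from the solution. The distance is at least $2$ if $u_i$ and $v_j$ are closed, and at least $3$ if its row and column are bare. At most $k$ clients are at centers, and their rows are not bare. So the average cost is at least
$$1+a(1-x)(1-y)+bxy-\frac{2^z}{k}\ \ge\ \beta'-\frac{a+b}{4}(x-y)^2-\frac\delta2 .$$
Here we used $a(1-s)^2+bs^2\ge ab/(a+b)$ for $s=(x+y)/2$. Ratio $\beta'-\delta$ therefore forces $|x-y|\ge\sqrt{2\delta/3^z}$.

**Recourse:** When all clients are at their first locations, only the rows matter. The same count bounds the average cost from below by $1+a(1-x)+by-\delta/2$. If $y\ge x$, this is at least $1+a-\delta/2>\beta'-\delta$, because $b\ge a$. So $x>y$ at the start, and by symmetry $x<y$ at the end. Some move changes the sign of $x-y$, and one of its two updates has recourse $\Omega(\sqrt\delta\,k)$. ∎

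**Theorem 13.** *Suppose both the algorithm and the optimum may open centers only at current clients. For $\delta\in(0,1)$ and infinitely many $k$, ratio $2^z-\delta$ requires amortized recourse $\Omega(\delta^2k)$, even with unit weights.*

*Proof.* Take $m=\lceil4^{z+1}/\delta\rceil$ stars with $n\ge2^{z+1}/\delta$ leaves each, and let $k=(m-1)n+1$. A hub has distance $1$ from its own leaves, and all other distances are $2$. Every leaf holds a client. One more client visits the hubs cyclically, so a round takes $2m$ updates.

When this client is at hub $i$, the optimum is at most $n$: open this hub and all leaves of the other stars. The algorithm has at least $n-1$ closed leaves. If $n_i$ of them belong to star $i$, its cost is at least $2^z(n-1-n_i)$. Hence $n_i\ge\delta n/2^z-1\ge\delta n/2^{z+1}$.

So at least $m\delta n/2^{z+1}\ge2^{z+1}n$ different leaves are closed at some time during a round. At its end at most $2^zn$ leaves are closed, since each costs at least $1$. Thus every round opens at least $2^zn$ centers. The amortized recourse is $\Omega(n/m)=\Omega(\delta^2k)$. ∎

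### 4.6 Running Time

Let $z\in\{1,2\}$, and let $V$ be given explicitly with rational distances and weights. A phase makes $O(k)$ calls to Static. An $\epsilon$-center can be found by trying all points of $V$, and Algorithm 1 needs $O(1+\log\Delta)$ iterations. The times in Algorithm 3 can be generated by polynomials of degree at most three over a binary field of size $O(k+q)$, which gives $O((k+q)^4)$ outcomes. So apart from Static, both dynamic algorithms are deterministic and take time polynomial in the input size and $1/\epsilon$.

In metrics of fixed doubling dimension, both problems have a static PTAS [11]. There Theorem 8 gives ratio $1+\epsilon$ in polynomial time for fixed $\epsilon$. In general metrics one can use the $(3+\epsilon)$-approximation for $k$-median of [1]. The recent preprint [17] gives a deterministic polynomial-time $(1+2/e+\epsilon)$-approximation. With it, our polynomial-time ratios for $k$-median become $1+2/e+\epsilon$ in the amortized setting and $3/2+3/e+\epsilon$ in the worst case.

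## 5 Conclusion

A short step towards a smaller solution, similar to the one Jansen and Klein used to save bins, is one ingredient of a robust approximation scheme for clustering. The optimal amortized recourse for ratio $1+\epsilon$ is $\Theta(1/\epsilon^2)$ for $k$-median and $\Theta(1/\epsilon^3)$ for $k$-means. With worst-case recourse independent of $k$, the threshold for $k$-median is exactly $3/2$.

Some questions remain open. We place the worst-case threshold for $k$-means only between $23/8$ and $3$. For $k$-median with centers at current clients, we place it between $2$ and $3$. We have not optimized the constants or the exponent in Theorem 9. Finally, our update time is only polynomial, and we do not know whether the same ratios are possible with the $\tilde O(k)$ update time of [2].

## References

[1] V. Arya, N. Garg, R. Khandekar, A. Meyerson, K. Munagala, V. Pandit. Local search heuristics for $k$-median and facility location problems. *SIAM J. Comput.* 33(3), 2004.

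[2] S. Bhattacharya, M. Costa, E. Farokhnejad. Fully dynamic $k$-median with near-optimal update time and recourse. STOC 2025. arXiv:2411.03121.

[3] S. Bhattacharya, M. Costa, N. Garg, S. Lattanzi, N. Parotsidis. Fully dynamic $k$-clustering with fast update time and small recourse. FOCS 2024. arXiv:2408.01325.

[4] N. Buchbinder, R. Levin, Y. Yang. Competitively consistent clustering. ICML 2025. arXiv:2508.10800.

[5] T.-H. H. Chan, S. H.-C. Jiang, T. Wu, M. Zhao. Online clustering with nearly optimal consistency. ICLR 2025.

[6] M. Chrobak, C. Kenyon, N. Young. The reverse greedy algorithm for the metric $k$-median problem. *Inf. Process. Lett.* 97(2), 2006.

[7] P. Dütting, F. Fusco, S. Lattanzi, A. Norouzi-Fard, O. Svensson, M. Zadimoghaddam. The cost of consistency: submodular maximization with constant recourse. STOC 2025.

[8] C. Fan. Dynamic $k$-median with worst-case update time and recourse. arXiv:2611.17296, 2026.

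[9] H. Fichtenberger, S. Lattanzi, A. Norouzi-Fard, O. Svensson. Consistent $k$-clustering for general metrics. SODA 2021. arXiv:2011.06888.

[10] S. Forster, A. Skarlatos. Dynamic consistent $k$-center clustering with optimal recourse. SODA 2025. arXiv:2412.03238.

[11] Z. Friggstad, M. Rezapour, M. R. Salavatipour. Local search yields a PTAS for $k$-means in doubling metrics. *SIAM J. Comput.* 48(2), 2019.

[12] K. Jain, V. V. Vazirani. Approximation algorithms for metric facility location and $k$-median problems using the primal-dual schema and Lagrangian relaxation. *J. ACM* 48(2), 2001.

[13] K. Jansen, K.-M. Klein. A robust AFPTAS for online bin packing with polynomial migration. arXiv:1302.4213, 2013.

[14] J. Łącki ⓡ B. Haeupler ⓡ C. Grunau ⓡ V. Rozhoň ⓡ R. Jayaram. Fully dynamic consistent $k$-center clustering. SODA 2024. arXiv:2307.13747.

[15] S. Lattanzi, S. Vassilvitskii. Consistent $k$-clustering. ICML 2017.

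[16] S. Li, O. Svensson. Approximating $k$-median via pseudo-approximation. *SIAM J. Comput.* 45(2), 2016.

[17] OpenAI. The approximation threshold for metric $k$-median. Preprint, github.com/openai/math, September 2026.
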